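\documentclass[reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tate}{\widehat H}
\newcommand{\wT}{\widetilde T}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\psr}[1]{[\![#1]\!]}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
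\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Slices at an odd prime and the $3$-primary Kervaire invariant problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kervaire invariant classes lie on the $2$-line of the mod $p$ Adams spectral sequence. Ravenel for $p\ge5$, and Hill--Hopkins--Ravenel for $p=2$, showed that only finitely many of them survive. We prove this at the remaining prime: for $p=3$, the class $b_j$ does not survive when $j\ge4$. Only the class in the $322$-stem is left undecided. The proof uses the action of $C_9$ on Lubin--Tate theory of height $6$, as proposed by Hill--Hopkins--Ravenel, but it does not need an odd-primary Real bordism spectrum. We build a substitute for the slice tower directly from Tate spectra, and its bottom layer is governed by $\THH(\F_3)$. The main new input is that an isogeny of tori induces a finite free extension on filtered Tate cohomology.
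\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{HHR}, Hill, Hopkins and Ravenel show that the Kervaire invariant classes $h_j^2$ do not survive the mod $2$ Adams spectral sequence for $j\ge7$. At an odd prime the corresponding classes are
\[ b_j\in\Ext_{\mathcal A}^{2,\,2(p-1)p^{j+1}}(\F_p,\F_p),\qquad j\ge0. \]
Ravenel \cite{Rav78} proved in 1978 that for $p\ge5$ only $b_0$ survives. This is false at $p=3$, where $b_1$ supports Toda's differential but $b_2$ survives \cite[\S6.4]{Green}. As far as we know, the fate of $b_j$ at the prime $3$ has remained open for every $j\ge3$.

Hill, Hopkins and Ravenel proposed a strategy for this case \cite{HHR3}: detect the $b_j$ using the action of $C_9$ at height $6$, and then prove periodicity and gap theorems with the slice filtration. At the prime $2$, the slices can be computed because they come from the Real bordism spectrum $\MU_{\mathbb R}$. The strategy therefore calls for a $C_3$-analogue of $\MU_{\mathbb R}$ with enough multiplicative structure to control its norms. Despite real progress \cite{HSW,HKSZ}, this has been the missing piece.

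Sulyma \cite{Sulyma} computed a slice tower which has nothing to do with $\MU_{\mathbb R}$, that of $\THH$ of a perfectoid ring. His inputs are the Hill--Yarnall description of slice connectivity by geometric fixed points \cite{HY}, and the comparison of geometric fixed points with Tate spectra. He suggested that such arguments should be useful beyond $\THH$. In this paper we take up that suggestion, and apply it to the problem for which the slice filtration was developed.

\begin{theorem}\label{thm:main}
Let $p=3$. For $j\ge4$, the class $b_j$ is not a permanent cycle in the Adams spectral sequence of the sphere.
\end{theorem}

The class $b_j$ lies in stem $4\cdot3^{j+1}-2$. Thus $3$-primary elements of Kervaire invariant one exist in stems $10$ and $106$, possibly in stem $322$, and nowhere else. We do not decide the case of stem $322$.

Let $E$ be the Lubin--Tate spectrum of height $6$ described in \S\ref{sub:formal}, with its action of $C_9$. Theorem \ref{thm:main} follows from a short detection argument and the next statement, which replaces both the periodicity theorem and the gap theorem.

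\begin{theorem}\label{thm:gap9}
If $243$ divides $m$, then the map
\[ \pi_{2m-2}(\tau_{\ge2m}E)^{hC_9}\longrightarrow H^2(C_9;\pi_{2m}E) \]
is zero.
\end{theorem}

We do not compute the homotopy fixed point spectral sequence for $C_9$. We need the whole spectral sequence for the subgroup $C_3$, and then one differential for the quotient group. Write $\doteq$ for equality up to a unit.

\begin{theorem}\label{thm:tate}
The Tate spectral sequence for $C_3$ acting on $E$ has $E_2$-page
\[ \Lambda_A(h_1,h_2,h_3)[u^{\pm1}], \]
where $u$ generates $\tate^{-2}(C_3;\Z)$ and $A$ is a regular graded local $\F_3$-algebra with parameters $\nu_1,\nu_2$. The classes $h_i$ and all elements of $A$ are permanent cycles. The differentials are generated by
\[ d_{2\cdot3^i-1}(u^{3^{i-1}})\doteq h_i,\qquad d_{4\cdot3^i-3}(u^{2\cdot3^{i-1}}h_i)\doteq\nu_i\qquad(i=1,2,3), \]
where $\nu_3$ is a unit of $A$.
\end{theorem}

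\begin{remark}
The choice of $C_9$ and height $6$, the detection by a formal module, and the use of norms to obtain periodicity are all due to Hill--Hopkins--Ravenel \cite{HHR,HHR3}, building on \cite{Rav78}. They predicted Theorem \ref{thm:main}. They also announced the structure of $\pi_*E$ as a module over the group and the pattern of differentials in Theorem \ref{thm:tate}; see \cite{Hill}. We know of no published proof of Theorem \ref{thm:tate}, and we give a complete one. Its analogue at height $p-1$ is due to Hopkins--Miller (see \cite{Nave}), and its analogue at $p=2$ to Hahn--Shi \cite{HahnShi}.
\end{remark}

\subsection{Isogenies and orientations}
The hard part of Theorem \ref{thm:tate} is that the $h_i$ are permanent cycles. At the prime $2$ the corresponding fact comes from a Real orientation. Hahn--Senger--Wilson \cite{HSW} identified the space that should carry an odd-primary orientation: it is the classifying space $Q$ of the torus $\{z_0z_1z_2=1\}$, with $C_3$ permuting the coordinates. They showed how such an orientation produces equivariant homotopy classes, and they constructed one at height $p-1$.

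We construct the shadow of such an orientation in filtered Tate cohomology. The space $Q$ is a circle bundle over $P=(\CP^\infty)^3$, and the obstructions are the orientability and the Euler class of this bundle. Both disappear on pulling back along the self-map $1-g$ of $P$, where $g$ generates $C_3$. On the fixed locus of the formal group, $1-g$ becomes the isogeny $1-\zeta_3$, which is finite and free. The obstructions therefore vanish before pulling back.

This gives a gap in the Tate spectra $(\tau_{\ge n}E)^{tC_3}$ near degree $n/3$, which is where the Hill--Yarnall criterion says to truncate. The truncations form a tower with an action of $C_9/C_3$. On Tate spectra for this quotient, the bottom layer agrees with $\THH(\F_3)$. We show that the B\"okstedt generator supports a differential in this tower, and that a counterexample to Theorem \ref{thm:gap9} would make it a cycle.

\subsection{Overview}
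Part \ref{part:background} contains the background, homotopical in \S\ref{sec:htpy} and arithmetic in \S\ref{sec:arith}. The detection argument is in \S\ref{sub:novikov}. In Part \ref{part:results}, we prove Theorem \ref{thm:tate} in \S\ref{sec:c3}, and Theorems \ref{thm:gap9} and \ref{thm:main} in \S\ref{sec:slices}. Some open questions are listed in \S\ref{sec:questions}.

\part{Background}\label{part:background}

\section{Homotopical background}\label{sec:htpy}

We fix our indexing of the Tate spectral sequence in \S\ref{sub:tate}, recall norms in \S\ref{sub:norms}, and explain the relation to slices and $\THH$ in \S\ref{sub:thh}. All group actions are Borel actions. Throughout,
\[ G=C_9=\langle\gamma\rangle,\qquad g=\gamma^3,\qquad C=\langle g\rangle,\qquad K=G/C, \]
and $\rho$ is the real regular representation of a group of order $3$.

\subsection{Filtered Tate spectra}\label{sub:tate}
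We use the following standard facts \cite[\S\S I.2, I.3, II.4]{NS}. The first two apply equally to $K$.
\begin{enumerate}
\item The functor $(-)^{tC}$ is lax symmetric monoidal, compatibly with residual actions. It kills induced objects, and $(\Sigma^{k\rho}Y)^{tC}\simeq\Sigma^kY^{tC}$.
\item It commutes with Postnikov limits, and with products of uniformly bounded below spectra. In particular, a map of bounded below spectra which is an isomorphism on $\tate^*(C;\pi_*(-))$ is an equivalence on Tate spectra.
\item If $Y$ is bounded below with a $G$-action, then $Y^{tG}\simeq(Y^{tC})^{hK}$.
\end{enumerate}

Let $Y$ be a spectrum with a $C$-action and with homotopy in even degrees. For even $n$, set
\[ T^n(Y)=(\tau_{\ge n}Y)^{tC},\qquad \gr^n(Y)=T^n(Y)/T^{n+2}(Y),\qquad T_{s,n}(Y)=\pi_sT^n(Y). \]
This filtration is complete and multiplicative. A fiber sequence of even spectra gives a fiber sequence of filtrations. We index the resulting Tate spectral sequence by the \emph{stem} $s$ and the \emph{filtration} $n$:
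\[ \cE_2^{s,n}=\pi_s\gr^n(Y)=\tate^{n-s}(C;\pi_nY),\qquad d_r\colon\cE_r^{s,n}\to\cE_r^{s-1,n+r-1}. \]
The image in $\cE_2^{s,n}$ of a class in $T_{s,n}(Y)$ is its \emph{leading term}. The \emph{weight} of the bidegree $(s,n)$ is $n-3s$. Thus $d_r$ raises weight by $r+2$, and we call $r+2$ its \emph{jump}.

Let $u\in\tate^{-2}(C;\Z)$ be the inverse of the Euler class of the reduced regular representation. It has bidegree $(2,0)$ and weight $-6$. Up to powers of $u$, a class of even stem is represented by an invariant element of $\pi_*Y$, and a class of odd stem by an element killed by $\tr=1+g+g^2$.

\subsection{Norms}\label{sub:norms}
Let $H$ have order $3$, and let $Y$ be an $\mathbb E_\infty$-ring with an $H$-action. The identity of $Y$ extends to an equivariant ring map $Y^{\otimes H}\to Y$. So $y\in\pi_sY$ determines an equivariant map
\[ \Nm(y)\colon S^{s\rho}\to Y, \]
whose underlying class is the product of the conjugates of $y$. On Tate spectra it gives a class $N(y)\in\pi_sY^{tH}$. The operation $N$ is induced by a map of ring spectra $Y\to Y^{tH}$, namely the Tate diagonal \cite[\S III.1]{NS} followed by multiplication. An element $h\in H$ acts on $Y^{tH}$ by a map homotopic to the identity, so
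\begin{equation}\label{eq:invariance}
N\circ h\simeq h\circ N\simeq N.
\end{equation}

These constructions apply to filtered rings, where they triple the filtration. In particular, if $Y$ is even and $H=C$, then $y\in\pi_nY$ gives $N(y)\in T_{n,3n}(Y)$, of weight $0$. Its leading term is $y\cdot gy\cdot g^2y\cdot u^{-n}$. Taking leading terms gives a ring homomorphism $\pi_*Y\to\cE_2$, also written $N$, whose image consists of permanent cycles.

\subsection{Slices and THH}\label{sub:thh}
The slice tower of a genuine $C$-spectrum lifts the Postnikov tower of its underlying spectrum $Y$. By \cite{HY}, the geometric fixed points of the $n$th slice cover are $\lceil n/3\rceil$-connective, so they map to $\tau_{\ge\lceil n/3\rceil}T^n(Y)$. We will work directly with truncations of this kind, and no genuine equivariant theory is needed in the proofs. Our tower plays the role of the localized slice tower of \cite{MSZ}.

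B\"okstedt periodicity and the Segal conjecture for $\THH(\F_3)$ enter in the following form \cite[Corollary IV.4.13]{NS}. Give $\Z$ the trivial $G$-action. Then $\tau_{\ge0}\Z^{tC}\simeq\THH(\F_3)$ as rings with $K$-action, and
\begin{equation}\label{eq:bokstedt}
\pi_*(\tau_{\ge0}\Z^{tC})^{tK}=\F_3[\sigma^{\pm1}],\qquad|\sigma|=2.
\end{equation}
Here $\sigma$ is the image of the B\"okstedt generator under the cyclotomic Frobenius.

\section{Arithmetic background}\label{sec:arith}

In \S\ref{sub:formal} we define $E$ and describe the fixed loci of $C$ and $G$. In \S\ref{sub:novikov} we show that the cohomology of $G$ detects the Kervaire classes.

\subsection{Formal modules}\label{sub:formal}
Let $\xi$ be a primitive ninth root of unity, $\cO=\Z_3[\xi]$ and $\varpi=\xi-1$. Consider the Lubin--Tate formal $\cO$-module with $[\varpi](x)=\varpi x+x^3$. Its reduction $\Gamma$ over $\F_3$ has height $6$, and on $\Gamma$ we have
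\begin{equation}\label{eq:xi}
[\xi](x)=x+x^3+\dotsb.
\end{equation}
Let $E$ be the Lubin--Tate spectrum of $(\F_3,\Gamma)$. By the Goerss--Hopkins--Miller theorem \cite{GH}, $G$ acts on the $\mathbb E_\infty$-ring $E$ through $\gamma\mapsto\xi$. Write $S=\pi_*E=S_0[w^{\pm1}]$ with $|w|=2$. The ring $S_0$ is a power series ring over $\Z_3$ in five variables. Let $\fm$ be the maximal graded ideal of $S$. The group $G$ acts trivially on $S/\fm=\F_3[w^{\pm1}]$, so all traces lie in $\fm$.

For a ring $B$ with $C$-action, let $\bar B$ be its quotient by the ideal generated by all $gb-b$.

\begin{lemma}\label{lem:loci}
\leavevmode
\begin{enumerate}
\item We have $\bar S=\F_3\psr{a_1,a_2}[w^{\pm1}]$. Over $\bar S$, the element $g$ acts on the formal group through an action of $\Z_3[\zeta]$, where $\zeta$ is a primitive cube root of unity. Putting $a_3=1$, we have for $i=1,2,3$
\[ [1-\zeta](x)\doteq a_ix^{3^i}\mod(a_1,\dotsc,a_{i-1},x^{3^i+1}). \]
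\item The elements $\gamma s-s$, for $s\in S$, generate $\fm$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h$ be $g$ or $\gamma$, and let $\cO'\subset\cO$ be the $\Z_3$-algebra generated by the corresponding root of unity. The quotient of $S_0$ by the elements $hs-s$ classifies the deformations of $\Gamma$ to which $h$ lifts. Lifts of endomorphisms are unique, so these deformations carry an action of $\cO'$. The action on the Lie algebra makes the base an $\cO'$-algebra, and they are exactly the deformations of $\Gamma$ as a formal $\cO'$-module.

The $\cO'$-height $d$ of $\Gamma$ is $3$ for $g$ and $1$ for $\gamma$. By \cite[\S4]{Drinfeld} (see also \cite[\S12]{GrossHopkins}), the universal deformation lives over $\cO'\psr{a_1,\dotsc,a_{d-1}}$, and on the special fiber a uniformizer acts by a series of the stated form. Finally, $h$ multiplies $w$ by the root of unity or its inverse. So the graded quotient is obtained by also killing a uniformizer of $\cO'$.
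\end{proof}

\subsection{The Novikov $2$-line}\label{sub:novikov}
Write $\Ext^{*,*}(M)$ for $\Ext_{\BP_*\BP}^{*,*}(\BP_*,M)$ at $p=3$. Evaluating cocycles on automorphisms of the formal group gives the usual map $\Ext^{s,t}(\BP_*)\to H^s(G;S_t)$, and similarly modulo $3$. Let $\delta$ be the Bockstein from mod $3$ to integral coefficients.

Fix $j\ge1$. For $0\le i\le j$ with $i\equiv j\bmod2$, put $s=(3^{j+1-i}+1)/4$ and
\[ z_i=\frac{(v_2+v_1t_1^3-v_1^3t_1)^{s3^i}-v_2^{s3^i}}{v_1^{3^i}}\in\BP_*\BP/3. \]
This is a $1$-cocycle. By Miller--Ravenel--Wilson \cite[Theorem 2.6]{MRW}, the group $\Ext^{2,4\cdot3^{j+1}}(\BP_*)$ is an $\F_3$-vector space with basis the classes $\beta_{s3^i/3^i}=\delta(z_i)$. (They modify $v_2^{s3^i}$ by a multiple of $v_1$, which is a triangular change of basis. Compare \cite[\S6.4]{Green}.)

\begin{lemma}[Detection]\label{lem:detect}
If $\beta\in\Ext^{2,4\cdot3^{j+1}}(\BP_*)$ has nonzero Thom reduction in $\Ext^2_{\mathcal A}(\F_3,\F_3)$, then its image in $H^2(G;S)$ is nonzero.
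\end{lemma}
\begin{proof}
Write $\beta=\delta(z)$ with $z=\sum c_iz_i$, and let $I=(3,v_1,v_2,\dotsc)$. For $i<j$ we have $s\ge7$, so $z_i\in(v_1,v_2)^6$. Since $I$ is invariant, $\delta(z_i)$ is then represented by a cocycle in $I^5$, and its Thom reduction vanishes. Hence $c_j\ne0$.

Both $v_1$ and $v_2$ vanish in $S/\fm$, and $z_j\equiv t_1^{3^{j+1}}\bmod v_1$. By \eqref{eq:xi}, $t_1(\gamma)$ is nonzero in $S/\fm$. So $z$ has nonzero image in $H^1(G;\F_3)=\Hom(G,\F_3)$.

The formal $\cO$-module over $\cO$ is classified by an equivariant map $S\to\cO[w^{\pm1}]$, where $G$ acts trivially on $\cO$ and $\gamma w=\xi^{\pm1}w$. The action in degree $4\cdot3^{j+1}$ is trivial. We have just seen that $z$ is nonzero in $H^1(G;\cO/3)$. Since $H^1(G;\cO)=0$, its Bockstein is nonzero in $H^2(G;\cO)$.
\end{proof}

\part{Results}\label{part:results}

\section*{Notation}
We keep the notation $G,C,K,E,S,\fm$ of Part \ref{part:background}, and put $e=\tau_{\ge0}E$. We abbreviate $T^n(E)$, $\gr^n(E)$ and $T_{s,n}(E)$ to $T^n$, $\gr^n$ and $T_{s,n}$. Thus $T^\bullet$ is a filtered $\mathbb E_\infty$-ring with $K$-action, and $T^0=e^{tC}$. Its spectral sequence is $\cE_r$. For a $C$-space $Z$ we write $T_{s,n}(Z)$ and $\cE_r(Z)$ for the groups attached to $E^{Z_+}$, and $\wT_{s,n}(Z)$ for the reduced version. Power series rings and completions are taken in the graded sense.

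\section{$C_3$ calculations}\label{sec:c3}

We construct the orientation in \S\ref{sub:tools}. In \S\ref{sub:e2} we use it to identify $\cE_2$, and in \S\ref{sub:diffs} we determine the differentials.

\subsection{Tools}\label{sub:tools}
Let $\T$ be the circle group, and let $C$ permute the factors of $\T^3$. Let $P=B\T^3$, and let $Q$ be the classifying space of the kernel of the product map $\T^3\to\T$. The product map defines an equivariant line bundle $L$ on $P$, whose circle bundle is $\iota\colon Q\to P$. The homomorphism
\[ (z_0,z_1,z_2)\longmapsto(z_0/z_1,\,z_1/z_2,\,z_2/z_0) \]
induces equivariant maps $q\colon P\to Q$ and $\psi=\iota q\colon P\to P$. The bundle $\psi^*L$ is equivariantly trivial, and $q$ is constant on the diagonal $\CP^\infty\subset P$.

Choose a complex orientation $x$ of $e$. Let $x_0$ be its pullback to the first factor of $P$, and put $x_i=g^ix_0$. Then
\[ B=\pi_*E^{P_+}=S\psr{x_0,x_1,x_2}. \]
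The monomials in the $x_i$ are permuted freely, apart from the powers of $x_0x_1x_2$, which are refined by the powers of $\Nm(x_0)$. They give an equivariant splitting
\begin{equation}\label{eq:split}
e^{P_+}\simeq\prod_{k\ge0}\Sigma^{-2k\rho}e\ \times\ (\text{induced}),
\end{equation}
and a compatible one for $E$. Putting $X=N(x_0)\in T_{-2,-6}(P)$, we get
\[ T_{*,*}(P)=T_{*,*}\psr X,\qquad\cE_2(P)=\cE_2\psr X. \]

We have $\bar B=\bar S\psr x$, with every $x_i$ mapping to $x$. Over $\bar B$, the three tautological points of the formal group are $a,\zeta a,\zeta^2a$, for a suitable choice of $\zeta$. Therefore $\psi^*$ acts on $\bar B$ by substituting $[1-\zeta](x)$ for $x$. Also the Euler class of $L$ vanishes in $\bar B$, so $B\to\bar B$ factors through $\pi_*E^{Q_+}$.

Since $3=0$ in $\bar B$, each group $\tate^i(C;\bar B)$ is a copy of $\bar B$. So every class in $\cE_2$, $\cE_2(P)$ or $\cE_2(Q)$ has a \emph{residue} in $\bar S\psr x$, obtained by reducing a representing element. Residues are multiplicative when one factor has even stem, and the residue of $X$ is $x^3$. The residue of a class in $T_{*,*}$ means the residue of its leading term.

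The continuous homomorphism $N\colon B\to\cE_2(P)$ factors through $\bar B$. Writing $[1-\zeta](x)=\sum c_kx^k$, we find that in $\cE_2\psr X$
\begin{equation}\label{eq:psiX}
\psi^*X=\sum_{k\ge1}N(c_k)X^k.
\end{equation}

\begin{lemma}[Freeness]\label{lem:free}
Let $Z$ be $P_+$ or the Thom space $P^L$, and let $Z'$ be its pullback along $\psi$, namely $P_+$ or $\Sigma^2P_+$. Then the map
\[ \bigoplus_{i=0}^{26}\wT_{*,*}(Z)\longrightarrow\wT_{*,*}(Z'),\qquad(m_i)\longmapsto\sum_i\psi^*(m_i)X^i \]
is bijective.
\end{lemma}
\begin{proof}
The map comes from a map of complete filtered spectra, so it suffices to prove the statement on $\cE_2$. For a finitely generated $B$-module $M$ with a semilinear $C$-action, the same formula (with $X$ replaced by $x_0x_1x_2$) defines a natural map of Tate complexes
\[ \kappa_M\colon\bigoplus_{i=0}^{26}M^{tC}\longrightarrow(B\otimes^{\mathbb L}_{\psi^*,B}M)^{tC}. \]
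Call $M$ \emph{good} if $\kappa_M$ is an equivalence. If two terms of a short exact sequence are good, so is the third. Induced modules are good, since both sides vanish.

First, $B$ is good. By Lemma \ref{lem:loci}, $c_k$ lies in the maximal ideal for $k<27$, and $c_{27}$ is a unit. We have $\cE_2=\lim_l\tate^*(C;S/\fm^l)$, and the $N(c_k)$ with $k<27$ act nilpotently on each term. So by \eqref{eq:psiX} the claim is Weierstrass division by a series of Weierstrass degree $27$.

Now consider the equivariant exact sequence
\begin{equation}\label{eq:crossings}
0\to B/x_0x_1x_2\to\bigoplus_{i\in\Z/3}B/x_i\to\bigoplus_{i\in\Z/3}B/(x_i,x_{i+1})\to S\to0.
\end{equation}
The first term is good because $B$ is, and the middle terms are induced. Hence $S$ is good.

Finally let $M=\pi_*E^{P^L}$, which is free of rank one over $B$. Tensor \eqref{eq:crossings} with $M$. The middle terms remain induced, and the last becomes a shift of $S$. Hence $M/x_0x_1x_2$ is good. In other words, the endomorphism $x_0x_1x_2$ of $M$ acts invertibly on the cofiber of $\kappa_M$. But the source and target of $\kappa_M$ are derived complete for this endomorphism, since they are computed by periodic complexes with complete terms. So the cofiber is zero.
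\end{proof}

We will also need to restrict classes to fixed points. If $Z$ is simply connected, then replacing $E$ by $e$ changes neither $\tau_{\ge-2}E^Z$ nor $\tau_{\ge0}E^{Z_+}$. So a class in $\wT_{*,-2}(Z)$ or $T_{*,0}(Z)$ has a natural image in $\pi_*(e^{Z_+})^{tC}$. The classes $X$ and $\psi^*X$ also have versions there, being norms of classes in $e$-cohomology. Given an equivariant map to $Z$ from a space with trivial action, we can pull back such a class to the $T^0$-cohomology of that space. We call this \emph{restriction}. It is compatible with products and boundary maps. By \eqref{eq:split}, the passage from $E$ to $e$ on $P$ simply sends each coefficient of a power series to its image in $\pi_*T^0$.

\begin{proposition}[Orientation]\label{prop:orient}
There is a class $f\in\wT_{-1,-2}(Q)$ with the following properties.
\begin{enumerate}
\item $T_{*,*}(Q)$ is a free $T_{*,*}\psr X$-module with basis $1,f$.
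\item The residue $\bar f(x)\in x\bar S\psr x$ has invertible linear coefficient.
\item The restriction of $f$ to the fiber circle of $\iota$ over the base point is the suspension of $\pm1\in\pi_0T^0$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:free}, the double suspension of $1$ in $\wT_{-2,-2}(\Sigma^2P_+)$ can be written as $\sum\psi^*(\Theta_i)X^i$. The class $X$ vanishes at the base point. So $\Theta=\Theta_0\in\wT_{-2,-2}(P^L)$ pulls back to the double suspension of $1$ on the fiber $S^2$. Since traces lie in $\fm$, any invariant element representing the leading term of $\Theta$ generates the $B$-module $\pi_*E^{P^L}$. Hence $\Theta$ is a basis of $\wT_{*,*}(P^L)$ over $T_{*,*}(P)$.

The three spaces in the cofiber sequence $Q\to P\to P^L$ have even $E$-cohomology, so we get a long exact sequence. By Lemma \ref{lem:free}, $\psi^*=q^*\iota^*$ is injective on $T_{*,*}(P)$. Thus $\iota^*$ is injective, and the sequence breaks up as
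\[ 0\to T_{*,*}(P)\xrightarrow{\iota^*}T_{*,*}(Q)\xrightarrow{\partial}\wT_{*-1,*}(P^L)\to0. \]
Let $f$ be a reduced class with $\partial f=\Theta$. Then (1) is clear, and (3) follows from the naturality of $\partial$.

For (2), represent the leading term of $f$ by an element of trace zero, and lift it to $b=\sum s_ix_i+\dotsb\in B$. Up to sign, $\tr(b)$ represents the leading term of $\Theta$, so it is a unit multiple of the Euler class of $L$. That Euler class has linear part $x_0+x_1+x_2$. Modulo $\fm$, the linear part of $\tr(b)$ is $(s_0+s_1+s_2)(x_0+x_1+x_2)$. So $s_0+s_1+s_2$ is a unit, and its residue is the linear coefficient of $\bar f$.
\end{proof}

For $i=1,2,3$, define
\begin{align*}
h_i&\in T_{2\cdot3^{i-1}-1,\ 2\cdot3^i-2}&&\text{to be the coefficient of $X^{3^{i-1}}$ in $q^*f$,}\\
\nu_i&\in T_{2\cdot3^i-2,\ 6\cdot3^i-6}&&\text{to be the coefficient of $X^{3^i}$ in $\psi^*X$.}
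\end{align*}
They have weights $1$ and $0$ respectively. We use the same names for their leading terms, which are permanent cycles by construction. The residue of $q^*f$ is $\bar f([1-\zeta](x))$. So Lemma \ref{lem:loci} gives
\begin{equation}\label{eq:residues}
\bar h_i\doteq a_i\mod(a_1,\dotsc,a_{i-1}).
\end{equation}

\begin{lemma}\label{lem:die}
The classes $h_i$ and $\nu_i$ map to zero in $\pi_*T^0$.
\end{lemma}
\begin{proof}
Restriction to the diagonal is a continuous $\pi_*T^0$-algebra map from $(\pi_*T^0)\psr X$ to the $T^0$-cohomology of $\CP^\infty$. It sends $X$ to the image of $x$ under the ring map $N\colon e\to T^0$. This is a complex orientation of $T^0$, so the restriction map is an isomorphism. It kills $q^*f$ and $\psi^*X$, because $q$ is constant on the diagonal.
\end{proof}

\subsection{Tate cohomology}\label{sub:e2}
By \eqref{eq:residues}, $h_3$ is represented by a unit of trace zero in $S_{52}$. Multiplying by a power of the invariant unit $w\cdot gw\cdot g^2w$, we obtain a unit $y_0\in S_{-2}$ of trace zero. Put $y_i=\gamma^iy_0$. For $i=0,1,2$, let $\delta_i=N(y_i)\in\cE_2^{-2,-6}$, and let $\epsilon_i\in\cE_2^{-1,-2}$ be the class represented by $y_i$. These have weights $0$ and $1$, and $K$ permutes each triple cyclically.

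\begin{proposition}\label{prop:e2}
Let $A$ be the completion of $\F_3[\delta_0^{\pm1},\delta_1^{\pm1},\delta_2^{\pm1}]$ at $\fm_A=(\delta_0-\delta_1,\delta_1-\delta_2)$.
\begin{enumerate}
\item $\cE_2=\Lambda_A(\epsilon_0,\epsilon_1,\epsilon_2)[u^{\pm1}]$.
\item $N$ induces an isomorphism $\bar S\cong A$. Hence $A$ consists of permanent cycles, $\fm_A=(\nu_1,\nu_2)$, and $\nu_3$ is a unit.
\item The classes $h_1,h_2,h_3$ form an $A$-basis of the weight $1$ part $\Omega=A\{\epsilon_0,\epsilon_1,\epsilon_2\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The $\F_3[G]$-module $D=S_{-2}/(3,\fm^2)$ has dimension $6$. The ring $S$ is generated by $S_{-2}$ and the inverse of a unit in it. So Lemma \ref{lem:loci}(2) shows that $(\gamma-1)D=\fm D$. Since $y_0\notin\fm D$, it generates $D$ over the local ring $\F_3[G]$, and $y_0,\dotsc,y_5$ is a basis of $D$. Consequently $S$ is obtained from the polynomial ring in six variables
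\[ S'=\Z_3[y_0,\dotsc,y_8]/(\tr y_0,\tr y_1,\tr y_2) \]
by inverting the $y_i$ and completing at $(3,y_i-y_0)$.

The ring $\Z_3[y_0,\dotsc,y_8]$ is a permutation module, with Tate cohomology $\F_3[\delta_0,\delta_1,\delta_2][u^{\pm1}]$. The three traces form a regular sequence, and each acts by zero on Tate cohomology. On dividing by $\tr y_i$, the long exact sequence therefore breaks into short exact sequences, and the boundary map sends $\epsilon_i$ to $1$. Odd classes square to zero, so
\[ \tate^*(C;S')=\F_3[\delta_0,\delta_1,\delta_2][u^{\pm1}]\otimes\Lambda(\epsilon_0,\epsilon_1,\epsilon_2). \]
Inverting $\prod y_i$ and completing at an invariant maximal graded ideal are flat base changes over the ring of invariants. So they commute with Tate cohomology.

(2) The homomorphism $N\colon\bar S\to A$ is continuous and sends $y_i$ to $\delta_i$. The presentation of $S$ above shows that it is an isomorphism. By \eqref{eq:psiX}, $\nu_i=N(c_{3^i})$, so the remaining claims follow from Lemma \ref{lem:loci}.

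(3) The residue of $\sum N(s_i)\epsilon_i$ is $\sum\bar s_i^3y_i$. So taking residues gives a linear map $\Omega/\fm_A\Omega\to\bar S/\fm^2\bar S$. Move the $h_i$ into a common degree by powers of $\delta_0$. By \eqref{eq:residues}, their images are linearly independent. Nakayama's lemma finishes the proof.
\end{proof}

\begin{corollary}\label{cor:K}
The groups $\tate^*(K;\cE_2^{s,n})$ vanish unless $s$ is even and $n\equiv0\bmod18$, or $s$ is odd and $n\equiv12\bmod18$. The unit map $\tate^{-s}(C;\Z)\to\cE_2^{s,0}$ is an isomorphism on $\tate^*(K;-)$ for every $s$.
\end{corollary}
\begin{proof}
The only $K$-invariant monomials in the $\delta_i$ are the powers of $\Delta=\delta_0\delta_1\delta_2$, which has filtration $-18$. By flat base change as above,
\[ \tate^*(K;A)=\tate^*(K;\F_3)[\Delta^{\pm1}]. \]
The modules $\Lambda^1\Omega$ and $\Lambda^2\Omega$ are induced. The generator $\epsilon_0\epsilon_1\epsilon_2$ of $\Lambda^3\Omega$ is invariant, of odd stem and filtration $-6$. Finally, $u$ is invariant.
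\end{proof}

\subsection{Computations}\label{sub:diffs}
The differentials are now forced by Lemma \ref{lem:die} and sparseness.

\begin{proof}[Proof of Theorem \ref{thm:tate}]
In view of Proposition \ref{prop:e2}, only the differentials remain. The central automorphism $-1$ of $\Gamma$ acts on $\cE_2^{s,n}$ by $(-1)^{n/2}$. So the jump of a nonzero differential is $\equiv3\bmod4$, and is at least $7$.

Fix $i$, and put $k=3^i$, $U=u^{k/3}$ and $A_i=A/(\nu_1,\dotsc,\nu_{i-1})$. The class $U$ has weight $-2k$. By Lemma \ref{lem:die}, $h_i$ and $\nu_i$ are killed by differentials originating in filtration $\ge0$. Thus
\begin{equation}\label{eq:deadline}
\text{$h_i$ dies by jump $2k+1$, and $\nu_i$ dies by jump $6k-3$.}
\end{equation}
Suppose inductively that the differentials with smaller index have occurred, leaving the page
\[ \Lambda_{A_i}(h_i,\dotsc,h_3)[U^{\pm1}]. \]

The next nonzero differential is determined by its value on $U$. All odd weights present are $\equiv1$ or $3\bmod2k$, so its jump is at least $2k+1$. By \eqref{eq:deadline} the jump is exactly $2k+1$, and $h_i$ is an $A_i$-multiple of $dU$. Since $h_i$ is part of a basis, $dU\doteq h_i$. The next page is
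\[ \Lambda_{A_i}(h_{i+1},\dotsc,h_3,z)[U^{\pm3}],\qquad z=U^2h_i. \]
Modulo $6k$, the class $z$ has weight $2k+1$. The even weights present lie in $\{0,2,2k+2\}$, and the odd weights lie in $\{1,2k+1,2k+3\}$.

Consider the jumps $J\equiv3\bmod4$ with $2k+1<J\le6k-3$. No such jump is possible on $U^3$, since $2k+3\equiv1\bmod4$. The only one possible on $z$ is $J=4k-1$, with $dz\in A_i$. Whatever $dz$ is, no other differential occurs in this range. So \eqref{eq:deadline} shows that $dz$ divides $\nu_i$ in $A_i$. If $i=3$, then $dz$ is a unit and we are done.

Let $i<3$. Then $\nu_i$ is prime in $A_i$, and we must show that $dz$ is not a unit. Make a finite extension of the residue field, which only extends scalars in the spectral sequence. As $\Gamma$ has height $3$ over $\Z_3[\zeta]$, we may then assume that the centralizer of $C$ contains an element of order $26$ acting faithfully on $w$ modulo $\fm$. This element fixes $U$, so it fixes $d(U^2\cdot dU)\doteq dz$. That class has filtration $4k-4$, and $26\nmid2k-2$. So its residue vanishes modulo $\fm$, and $dz\doteq\nu_i$. The following page is $\Lambda_{A_{i+1}}(h_{i+1},\dotsc,h_3)[U^{\pm3}]$, which completes the induction.
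\end{proof}

\begin{corollary}[Gap]\label{cor:gap}
We have $\pi_sT^n=0$ whenever $4\le n-3s\le9$. Moreover, $u^{27}$ is the leading term of a unit in $T_{54,0}$.
\end{corollary}
\begin{proof}
We have $\cE_r=0$ for $r>105$. The spectral sequence for $T^n$, obtained by discarding filtrations below $n$, therefore stabilizes at a finite page. So it converges strongly \cite[Theorem 7.1]{Boardman}.

A monomial has weight $\le3$ if its exponent of $u$ is nonnegative, and weight $\ge6$ otherwise. Up to multiplication by $A$ and the $h$'s, the differentials are $U^l\mapsto U^{l-1}h_i$ with $3\nmid l$, and $U^{3l+2}h_i\mapsto U^{3l}\nu_i$. Neither takes a nonnegative exponent to a negative one. So every permanent cycle of weight $\ge4$ is killed by classes of weight $\ge6$.

Suppose $4\le n-3s\le9$. A permanent cycle in stem $s$ and filtration $\ge n$ has weight $\ge4$. It is thus killed by classes in stem $s+1$ of filtration at least $3(s+1)+6\ge n$. These are present in the spectral sequence for $T^n$, which proves the first claim.

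The class $u^{27}$ is a permanent cycle, so it lifts to $T_{54,0}$. The lift is a unit because its leading term is a unit and the filtration is complete.
\end{proof}

\section{Slices of $E$}\label{sec:slices}

We now use the residual action of $K$. We construct the truncated tower in \S\ref{sub:tower}, and find the first differential in its $K$-Tate spectral sequence in \S\ref{sub:sss}. The main theorems are deduced in \S\ref{sub:kervaire}.

\subsection{The slice tower}\label{sub:tower}
For even $n\ge0$, let $c(n)=\lceil n/3\rceil-1$. This is the least stem of weight $\le3$ in filtration $n$. Define spectra with $K$-action
\[ W^n=\tau_{\ge c(n)}T^n,\qquad V^n=\tau_{\ge\lceil n/4\rceil}T^n. \]
The layers of $W^\bullet$ are easy to identify. We also need $V^\bullet$ because it is a filtered $\mathbb E_\infty$-ring, the function $\lceil n/4\rceil$ being subadditive.

\begin{proposition}\label{prop:tower}
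\leavevmode
\begin{enumerate}
\item $\pi_{-2}T^0=0$, and $\tate^*(K;\pi_{-1}T^0)=0$.
\item The map $(V^{12})^{tK}\to(V^2)^{tK}$ is an equivalence.
\item The map $(V^0/V^2)^{tK}\to(\tau_{\ge0}\gr^0)^{tK}$ is an equivalence, and these have homotopy ring $\F_3[\sigma^{\pm1}]$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first show that
\begin{equation}\label{eq:layers}
W^n/W^{n+2}\simeq\tau_{\ge c(n)}\gr^n.
\end{equation}
Write $c=c(n)$, so that $n-3c\in\{1,2,3\}$. By Corollary \ref{cor:gap}, $\pi_{c-1}T^{n+2}=0$. So $\tau_{\ge c}$ preserves the fiber sequence $T^{n+2}\to T^n\to\gr^n$. If $c(n+2)=c+1$, then $n+2-3c\in\{4,5\}$, so also $\pi_cT^{n+2}=0$. In either case $\tau_{\ge c}T^{n+2}=W^{n+2}$, which proves \eqref{eq:layers}.

We have $c(0)=-1$, $c(2)=0$ and $c(4)=1$. So \eqref{eq:layers} gives
\[ \pi_{-1}T^0=\cE_2^{-1,0},\qquad\pi_0T^2=\cE_2^{0,2}. \]
Both have vanishing $K$-Tate cohomology, by Corollary \ref{cor:K}. Together with Corollary \ref{cor:gap}, this proves (1). It also shows that $V^0\to W^0$ and $V^2\to W^2$ are equivalences on $K$-Tate spectra.

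By \eqref{eq:layers} and Corollary \ref{cor:K}, $(W^n/W^{n+2})^{tK}=0$ for $2\le n\le10$. Since $V^{12}=W^{12}$, this gives (2).

For (3), consider $V^0/V^2\to\tau_{\ge0}\gr^0\to\tau_{\ge-1}\gr^0=W^0/W^2$. We have seen that the composite and the second map are equivalences on $K$-Tate spectra, so the first map is too. By Corollary \ref{cor:K}, the same holds for the unit map $\tau_{\ge0}\Z^{tC}\to\tau_{\ge0}\gr^0$. Now apply \eqref{eq:bokstedt}.
\end{proof}

\subsection{The slice spectral sequence}\label{sub:sss}
The target of the first differential comes from the failure of the orientation $f$ to be invariant under $\gamma$. From here on, norms for the group $K$ are written $\Nm_K$ and $N_K$.

\begin{lemma}\label{lem:h}
There is a class $h\in\pi_1T^4=\pi_1V^4$ whose residue is a unit, and such that $N_K(h)$ maps to zero in $\pi_1(V^0)^{tK}$.
\end{lemma}
\begin{proof}
The element $\gamma$ commutes with $C$, so it acts on $T_{*,*}(Q)$ through its action on $E$. By Proposition \ref{prop:orient}(1), we can write
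\begin{equation}\label{eq:difference}
f-\gamma f=\varphi(X)+\chi(X)f
\end{equation}
with $\varphi,\chi\in T_{*,*}\psr X$. The series $\varphi$ has no constant term because $f$ is reduced. Let $h\in T_{1,4}$ be its coefficient of $X$.

Take residues in \eqref{eq:difference} and reduce modulo $\fm$. There $\gamma$ acts by substituting $[\xi^{\pm1}](x)$ for $x$. By \eqref{eq:xi} and Proposition \ref{prop:orient}(2), the left side is a unit times $x^3$, plus higher terms. The right side is $\bar\varphi(x^3)+\bar\chi(x^3)\bar f(x)$. Comparing coefficients of $x$ gives $\bar\chi(0)=0$. Comparing coefficients of $x^3$ then shows that $\bar h$ is a unit.

Next restrict \eqref{eq:difference} along the diagonal map $B\mu_3\to Q$, and further to the $2$-skeleton $M=S^1\cup_3e^2$ of $B\mu_3$. The $1$-skeleton is the fiber circle of $\iota$. The class $X$ restricts to the class of the pinch map $M\to S^2$, since it is an orientation on $\CP^\infty$. For dimension reasons we obtain
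\[ f-\gamma f=hX+\chi(0)f\qquad\text{in }[\Sigma^{-1}M,T^0]=[\Sigma^{-1}M,V^0]. \]
By Proposition \ref{prop:orient}(3), $f$ is $\pm1$ on the bottom cell. This has two consequences: $\chi(0)=0$ in $\pi_0T^0$, and $3=0$ in $\pi_0T^0$.

Now compose with the map of spectra $N_K\colon V^0\to(V^0)^{tK}$. By \eqref{eq:invariance} it kills $f-\gamma f$. So $N_K(h)$ vanishes when precomposed with the pinch map, which means that it is divisible by $3$. Hence it is zero.
\end{proof}

\begin{proposition}\label{prop:sigma}
If $3\nmid l$, then the map $\pi_{2l}(V^0)^{tK}\to\pi_{2l}(\tau_{\ge0}\gr^0)^{tK}=\F_3\cdot\sigma^l$ is zero.
\end{proposition}
\begin{proof}
Consider the multiplicative spectral sequence of the filtered ring $(V^\bullet)^{tK}$. By Proposition \ref{prop:tower}, its filtration $0$ part is $\F_3[\sigma^{\pm1}]$, and the boundary map out of this part lifts uniquely to $(V^{12})^{tK}$. So the first possible differential on it is a derivation
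\[ d\colon\F_3[\sigma^{\pm1}]\longrightarrow\pi_{*-1}(V^{12}/V^{14})^{tK}. \]
We have $d(\sigma^l)=l\sigma^{l-1}d\sigma$, and $\sigma$ is invertible. It therefore suffices to show that $d\sigma\ne0$.

Let $\eta=N_K(h)\in\pi_1(V^{12})^{tK}$. By Lemma \ref{lem:h} it dies in $(V^0)^{tK}$, so it is the boundary of a multiple of $\sigma$. We must show that it is nonzero in $\pi_1(V^{12}/V^{14})^{tK}$.

Since $V^{12}=\tau_{\ge3}T^{12}$, taking leading terms gives an equivariant map $V^{12}/V^{14}\to\Sigma^3\cE_2^{3,12}$. Here $\cE_2^{3,12}$ is the filtration $12$ part of $\Lambda^3\Omega$. Reducing modulo $\fm_A$, we get an equivariant composite
\[ S^\rho\xrightarrow{\Nm_K(h)}V^{12}/V^{14}\longrightarrow\Sigma^3\F_3, \]
whose underlying class is the reduction of $h\cdot\gamma h\cdot\gamma^2h$.

Write $h\equiv\delta_0^{-1}\sum\alpha_i\epsilon_i$ modulo $\fm_A$, with $\alpha_i\in\F_3$. The group $K$ acts trivially on $A/\fm_A$. So the reduction of $h\cdot\gamma h\cdot\gamma^2h$ is the circulant determinant of the $\alpha_i$, which in characteristic $3$ is $(\alpha_0+\alpha_1+\alpha_2)^3$. This is nonzero because the residue of $h$ is a unit. Thus the composite is a Thom class for $\rho$, and its image in $\pi_1(\Sigma^3\F_3)^{tK}$ is a unit multiple of the Euler class of the reduced regular representation. In particular it is nonzero.
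\end{proof}

\subsection{The Kervaire classes}\label{sub:kervaire}

\begin{proof}[Proof of Theorem \ref{thm:gap9}]
Since $243\mid m$, the integer $2m/9$ is divisible by $27$. By Corollary \ref{cor:gap}, there is a unit
\[ \omega=N(w)^{m/9}u^{2m/9}\in T_{2m/3,\,2m/3}. \]
The underlying class of $\Nm_K(\omega)$ is again a unit. Multiplication by it is therefore a $K$-equivariant equivalence of filtered spectra
\begin{equation}\label{eq:period}
\Sigma^{(2m/3)\rho}\,T^n\simeq T^{n+2m}.
\end{equation}

Let $\theta\in\pi_{2m-2}(\tau_{\ge2m}E)^{hG}$, and consider its image in $\pi_{2m-2}(T^{2m})^{hK}$. By fact (3) of \S\ref{sub:tate},
\[ \pi_{2m-2}(\gr^{2m})^{hK}=\tate^2(G;S_{2m})=H^2(G;S_{2m}), \]
so we must show that $\theta$ maps to zero in this group.

The obstructions to lifting $\theta$ to $(\tau_{\ge2m}T^{2m})^{hK}$ lie in $H^0(K;\pi_{2m-2}T^{2m})$ and $H^1(K;\pi_{2m-1}T^{2m})$. Both groups vanish, by \eqref{eq:period} and Proposition \ref{prop:tower}(1). Choose a lift, and follow it around the square
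\[
\begin{array}{ccc}
\pi_{2m-2}(\tau_{\ge2m}T^{2m})^{hK}&\longrightarrow&\pi_{2m-2}(\tau_{\ge2m}\gr^{2m})^{hK}\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
\pi_{2m-2}(\tau_{\ge2m}T^{2m})^{tK}&\longrightarrow&\pi_{2m-2}(\tau_{\ge2m}\gr^{2m})^{tK}.
\end{array}
\]
By \eqref{eq:period}, the bottom map is the map of Proposition \ref{prop:sigma} with $2l=2m-2-2m/3$. Here $l=2m/3-1$ is prime to $3$, so the bottom map is zero. The right map is an isomorphism, since the homotopy orbits are $2m$-connective. So the top map is zero, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $j\ge4$ and $m=2\cdot3^{j+1}$, so that $243\mid m$. Suppose $b_j$ is a permanent cycle. It cannot be a boundary, so it detects some $\theta\in\pi_{2m-2}\mathbb S_{(3)}$. The Novikov filtration of $\theta$ is at most its Adams filtration, and by sparseness it is $\equiv2\bmod4$. So $\theta$ is detected by a class $\beta\in\Ext^{2,2m}(\BP_*)$ whose Thom reduction is $b_j$.

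We now compare the Adams--Novikov and homotopy fixed point spectral sequences, as in \cite[\S11]{HHR}. In filtered form, $\theta$ lifts to $\operatorname{Tot}\tau_{\ge2m}(\MU^{\otimes\bullet+1})$ with leading term $\beta$. This totalization is the $m$th stage of the even filtration of the sphere \cite{HRW}. The even filtration is functorial in $\mathbb E_\infty$-rings, and its $m$th stage for $E$ is $\tau_{\ge2m}E$. So the lift maps to a class in $\pi_{2m-2}(\tau_{\ge2m}E)^{hG}$, whose image in $H^2(G;S_{2m})$ is the image of $\beta$. This image is zero by Theorem \ref{thm:gap9} and nonzero by Lemma \ref{lem:detect}, a contradiction.
\end{proof}

\section{Further questions}\label{sec:questions}

\begin{question}
Does $b_3$ survive? For $m=162$, the construction of $\omega$ would require $u^{36}$ to be a permanent cycle, and by Theorem \ref{thm:tate} it is not. A first step would be to decide whether the image of $\beta_{27/27}$ survives in the homotopy fixed point spectral sequence for $C_9$.
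\end{question}

\begin{question}
Does the class $f$ of Proposition \ref{prop:orient} come from a $\mu_3$-orientation of $E$ in the sense of \cite{HSW}? Can Lemma \ref{lem:free} be used to construct periodic forms of odd-primary Real bordism as ring spectra?
\end{question}

\begin{question}
Ravenel's proof for $p\ge5$ exhibits a differential on $\beta_{p^j/p^j}$. Can one extract from our argument a bound, independent of $j$, on the length of the Adams--Novikov differentials supported by the lifts of $b_j$ at $p=3$?
\end{question}

\end{document}
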